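\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Lc}{\mathcal L}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Localization for planar acoustic operators]{Anderson localization at all frequencies for uniformly elliptic acoustic operators on $\Z^2$}
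\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the acoustic operator on $\Z^2$ with independent, uniformly elliptic conductances with a regular density almost surely has pure point spectrum. All its eigenstates decay exponentially, and dynamical localization holds on every compact interval in the interior of the spectrum. The contrast of the medium is arbitrary. In particular, this determines the type of the lower spectrum, where homogenization forces waves to propagate freely over very long distances.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{General overview}
Let each edge $e=\{x,y\}$ of $\Z^d$ carry a conductance $a_e$ with
\begin{equation}\label{ell}
\tfrac1{C_0}\le a_e\le1,
\end{equation}
and set $d_e:=\delta_y-\delta_x$, for either orientation. The lattice acoustic operator
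\[H_a:=-\nabla\cdot a\nabla=\sum_ea_e\,d_ed_e^T\qquad\text{on }\ell^2(\Z^d)\]
describes unit masses joined by springs. For random coefficients, on the lattice or in the continuum, the following is known.
\begin{enumerate}[---]
\item For $d=1$, localization holds throughout the spectrum \cite{DKS,SS}.
\item For $d\ge2$, localization holds at high frequency and near spectral edges other than $0$, under suitable assumptions \cite{Faris,FK}.
\item Near $0$, Duerinckx and Gloria \cite{DG} used long-time homogenization in the continuum to show that eigenstates, if there are any, are widely spread. For $d=2$, their width at energy $\lambda$ is at least $\lambda^{\e-1}$.
\end{enumerate}
The spectral type near $0$ for $d\ge2$ is left open in \cite{DG}. Constants solve $H_au=0$ and disorder averages out on long wavelengths, so neither large-disorder nor Lifshitz-tail arguments are available. Physicists nevertheless predict that in two dimensions every mode of positive frequency is localized \cite{AALR,JSS}. We prove this prediction on the lattice.

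\subsection{Main result: localization of the whole spectrum}
Let the conductances be i.i.d.\ with law $\mu(da)=\rho(a)\,da$. We assume that
\begin{equation}\label{hyp}
\sqrt\rho\text{ is Lipschitz on }\R,\qquad \operatorname{supp}\rho\subset[\tfrac1{C_0},1],\qquad\max\operatorname{supp}\rho=1.
\end{equation}
The first condition holds for every $\rho\in C^2_c(\R)$, and the last one is a normalization. For $d=2$ the spectrum is then almost surely $[0,8]$.

\begin{theor}\label{th:main}
Let $d=2$ and assume \eqref{hyp}, with any $C_0>1$.
\begin{enumerate}[(i)]
\item \emph{Spectral localization:} Almost surely, $\ell^2(\Z^2)$ has an orthonormal basis of eigenstates of $H_a$, and every eigenstate decays exponentially.
\item \emph{Dynamical localization:} For every compact interval $I\subset(0,8)$ and $0<\zeta<1$,
\begin{equation}\label{dyn}
\E\Big[\sup_{|g|\le1}\big|\langle\delta_x,g(H_a)1_I(H_a)\delta_y\rangle\big|^2\Big]\le C_{I,\zeta}\,e^{-|x-y|^\zeta}\qquad\text{for all }x,y,
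\end{equation}
where the supremum runs over Borel functions.
\end{enumerate}
\end{theor}

\begin{rem}[Trapping of waves]
By (i), almost surely, every $u^\circ\in\ell^2(\Z^2)$ satisfies
\[\lim_{R\uparrow\infty}\sup_{t\ge0}\|\cos(t\sqrt{H_a})u^\circ\|_{\ell^2(\{|x|>R\})}=0.\]
The dispersion predicted by homogenization is therefore transient, however low the frequency and however weak the contrast.
\end{rem}

A few comments place this result in the literature.
\begin{enumerate}[---]
\item {\it The planar Anderson model:}\\
The closest earlier work is the recent manuscript \cite{OAI}. It proves pure point spectrum for the Schr\"odinger operator on $\Z^2$ with a uniformly distributed potential of any strength. It asserts neither exponential decay nor dynamical localization, and it does not treat disorder in the principal part. We use none of its results, but we owe it the overall plan: the Dirichlet energy of the scattering matrix, the one-port identity \eqref{identity}, the use of ever rarer resonant cells to emulate Cauchy variables, and the idea of showing that the limiting conductivity vanishes by combining a first variation, logarithmic capacity and the submean inequality.

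\item {\it What the present result requires:}\\
We construct resonant cells for uniformly elliptic conductances, and couple them to an arbitrary exterior by estimates on multi-affine polynomials (Section~\ref{sec:cells}). We add a weak absorption that can be removed without changing the law of the medium. It keeps all the scales of one induction step polynomially related (Section~\ref{sec:cond}). An average over the impedance of a source then gives superpolynomial decay in finite boxes, which starts the multiscale analysis (Section~\ref{sec:loc}).

\item {\it Limitations:}\\
The proof uses that each conductance is a rank-one parameter, so it does not cover the continuum operator of \cite{DG}. We also obtain no upper bound on the localization length as $\lambda\downarrow0$.
\end{enumerate}

\subsection{General strategy: from Ohm's law to insulation}
Giving some conductances a negative imaginary part attaches absorbing ports to the medium. The transmission probabilities between the ports form a resistor network. If a complex conductance is replaced by a real Cauchy variable, as in Lloyd's model \cite{Lloyd} (see also \cite{Sabot}), the mean Dirichlet energy of this network can only decrease.

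Bounded conductances are not Cauchy variables. However, at the center of a cavity with a very narrow resonance, only a tiny range of values matters and the tails can be cut off. We thus put ports in rare cavities, and compare successive generations of better and rarer cavities. The associated conductivities $D_n$ are almost decreasing, hence converge. As in the variational approach to homogenization \cite{AS}, convergence forces linear functions to be almost harmonic for the random network. In two dimensions, a ring can be almost disconnected from the other ports at a small capacity cost. Rotating the phase of this ring then shows that harmonicity is impossible unless $D_n\to0$.

\subsection*{Notation}
\begin{enumerate}[---]
\item From now on $d=2$, and $\lambda\in(0,8)$ is fixed. Constants $C,c>0$ depend only on $\lambda$ and $\rho$.
\item $O(N^{-\infty})$ denotes a quantity bounded by $C_mN^{-m}$ for every $m$.
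\item For matrices, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and Hilbert--Schmidt norms.
\item For $\Im\zeta<0$, $\Cc_\zeta$ is the Cauchy law with center $\Re\zeta$ and width $|\Im\zeta|$.
\item $\Lambda_L$ is the centered square of side $L$, and $\partial\Lambda_L$ is the set of its sites within distance $3$ of its complement. We write $H_L:=1_{\Lambda_L}H_a1_{\Lambda_L}$.
\end{enumerate}

\subsection{Large-scale insulation estimates}
Theorem~\ref{th:main} follows from an estimate at a single frequency. The probability that a wave injected at $o$ escapes through an absorbing boundary is
\[\mathcal T_L(o):=4\sum_{y\in\partial\Lambda_L}\big|(H_L-\lambda-i1_{\{o\}\cup\partial\Lambda_L})^{-1}(o,y)\big|^2.\]

\begin{theor}[Large-scale insulation]\label{th:ins}
Assume \eqref{hyp} and let $0<\lambda<8$. There is a sequence of multiples of six $L_n\uparrow\infty$ such that
\[\max_{o\in\Lambda_{L_n/3}}\E\big[\mathcal T_{L_n}(o)^{\frac12}\big]=O(L_n^{-\infty}).\]
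\end{theor}

\subsection*{Structure of the article}
Section~\ref{sec:primer} collects elementary facts on scattering matrices. Resonant cells are constructed in Section~\ref{sec:cells}. We prove that $D_n\to0$ in Section~\ref{sec:cond}, and deduce Theorems~\ref{th:ins} and~\ref{th:main} in Section~\ref{sec:loc}.

\section{A primer on scattering matrices}\label{sec:primer}
A \emph{network} is a finite subgraph of $\Z^2$, or a Dirichlet restriction, with real conductances and a finite family of \emph{ports} $v_k$. Each port is of the form $\sqrt\sigma d_e$ or $\sqrt\sigma\delta_x$, where $\sigma>0$ is its \emph{strength}. We set
\[M:=\sum_ea_ed_ed_e^T-\lambda-i\sum_kv_kv_k^T,\qquad G:=M^{-1},\qquad S_{jk}:=\delta_{jk}+2i\,v_j^TGv_k.\]
An edge may carry several ports, which we often merge into a complex conductance $a_e-i\sigma$. A site carrying a port may also carry a real potential.

A null vector of $M$ is orthogonal to all ports. It thus remains a null vector when the conductances and potentials at the ports are set to zero. The resulting determinant is a polynomial in the other conductances and does not vanish at the origin. In all the random networks below these conductances have a joint density, so $G$ exists almost surely.

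For real vectors $v$, the resolvent identity gives
\begin{equation}\label{ward}
\sum_k|v_k^TGv|^2=\Im v^TGv.
\end{equation}
In particular $|v_k^TGv_k|\le1$, and the symmetric matrix $S$ is unitary. We call $|v_k^T\psi|^2$ the power absorbed from $\psi$ by the port $k$.

Write $G_{eg}:=d_e^TGd_g$. As a function of $a_e$, the entry $G_{ee}$ is either zero or of the form $(a_e-\Sigma)^{-1}$ with $\Im\Sigma\ge0$. Hence, if $\Re a_e$ and $\Re a_g$ have law $\mu$, independently of each other and of everything else,
\begin{equation}\label{weg}
\E[\Im G_{ee}]\le C,\qquad\Pm[|G_{eg}|>t]\le C/t\quad\text{for }t\ge1.
\end{equation}
For $e\ne g$, this uses $|G_{eg}|^2\le(1+|G_{ee}|)(|G_{gg}|+|\tilde G_{gg}|)$, where $\tilde G$ is obtained by replacing $a_e$ with $a_e-i$. We also often use that, at a site $y$ without a site port,
\begin{equation}\label{site}
\lambda\delta_y=\sum_{e\ni y}\pm a_ed_e-M\delta_y,
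\end{equation}
where the conductances are the complex ones.

For functions $f,g$ on the ports with values in $\R$ or $\R^2$, identified with diagonal matrices, define
\[\Ec(f,g):=\sum_{j,k}|S_{jk}|^2(f_j-f_k)\cdot(g_j-g_k)=2\tr(fg)-2\tr(gS^*fS).\]
The \emph{energy} of $f$ is
\[\Ec(f):=\Ec(f,f)=\|[f,S]\|_2^2=\sum_k\Gamma_k(f),\qquad\Gamma_k(f):=\sum_j|S_{jk}|^2|f_j-f_k|^2.\]
We also set $m_k:=1-|S_{kk}|^2$. By \eqref{ward}, $m_k\le4\Im v_k^TGv_k$.

Split the ports into two groups, so that $S=\left(\begin{smallmatrix}A&T\\T^T&B\end{smallmatrix}\right)$. Replace $-iv_kv_k^T$ by $wv_kv_k^T$ for every $k$ in the second group, with $w\in\R$. By Woodbury's formula, the scattering matrix of the first group becomes
\begin{equation}\label{close}
S_z=A+zT(1-zB)^{-1}T^T,\qquad z=\tfrac{w+i}{w-i}.
\end{equation}
This rational function of $z$ is holomorphic in the unit disc and unitary on the circle. If $w$ has law $\Cc_{-i}$, then $z$ is uniform on the circle.

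\begin{lem}[Closing one port]\label{lem:port}
Fix a port $k$ on an edge $e$. Let $\Ec^\zeta$ be the energy of $f$ when the real conductance of $e$ is $\Re\zeta$ and the strength of $k$ is $-\Im\zeta$, the port being absent for real $\zeta$. Let $\Gamma^e$ be the value of $\Gamma_k(f)$ for $\zeta=-i$. Then, for $\Im\zeta<0$ and $\tau\ge2$,
\[\int\Ec^a\,\Cc_\zeta(da)\le\Ec^\zeta,\qquad\int|\Ec^a-\Ec^{-i}|\,\Cc_{-i}(da)\le C\Gamma^e\log\tau+C\tau^{-1}\osc(f)^2.\]
\end{lem}

\begin{proof}
We may assume that $f$ is scalar, $f_k=0$ and $m_k>0$. By \eqref{close}, $S_z=A+\omega TT^T$, where $T$ is a column with $|T|^2=m_k$ and $\omega=z/(1-zS_{kk})$. The trace formula for the energy yields
\begin{equation}\label{identity}
\Ec^a-\Ec^\zeta=-4\Re\big(\omega\,T^TfA^*fT\big)-2|\omega|^2(T^*fT)^2.
\end{equation}
As $\omega$ has mean zero on the circle, the first claim follows. For the second, note that
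\[|T^TfA^*fT|\le\Gamma_k(f),\qquad(T^*fT)^2\le m_k\Gamma_k(f),\]
while $\fint|\omega|\le C\log\frac2{m_k}$ and $\fint|\omega|^2=\frac1{m_k}$. The integral is thus at most $C\Gamma^e\log\frac2{m_k}$. If $m_k\le\tau^{-2}$, we conclude by $\Gamma^e\le m_k\osc(f)^2$.
\end{proof}

\section{Construction of resonant cells}\label{sec:cells}
For $r=2^n$, the lines $x_1\pm x_2\in2r\Z$ cut $\Z^2$ into \emph{cells} of radius $r$. These are translates of $Q=\{|x|_1\le r\}$, of area $|Q|=2r^2$. Each edge belongs to exactly one cell. We use the following terms for $Q$.
\begin{enumerate}[---]
\item The \emph{level} of a site is $|x|_1$. The site is \emph{inner} if its level is less than $r$.
\item The \emph{collar} is the set of edges incident to a site of level $r-1$. The other edges form the \emph{core}.
\item $\Lc$ is the set of sites of level $r-2$, $r-1$ or $r$.
\item The four edges incident to the vertices of $Q$ are its \emph{tips}.
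\end{enumerate}
The collars of the cells of radius $2r$ are contained in those of the cells of radius $r$.

Consider a network containing $Q$, with no site port in $Q$. Fix everything outside $Q$, as well as a vector $s$ that vanishes at inner sites. A \emph{filling} is a choice of conductances in $Q$ with $|a_e|\le4$ and $\Im a_e\le0$ for which $M$ is invertible. Set
\[\beta(s):=\inf_{\text{fillings}}\|Gs\|^2_{\ell^2(\Lc)}.\]
We call the collar \emph{free} if its conductances are $a_e-i\sigma_e$, where the $\sigma_e\in[0,1]$ are deterministic and the $a_e$ are i.i.d.\ with law $\mu$, independent of the core. The constants below do not depend on the exterior of $Q$ or on $s$.

\begin{prop}\label{prop:cell}
Let the collar be free and let $r$ be large.
\begin{enumerate}[(i)]
\item Take any filling of the core, and then reset the conductance of one edge $e$ of $Q$ to a value in $-i[1,2]$. Then $\E|d_e^TGs|^2\le Cr\beta(s)$.
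\item There are $\alpha>0$ and a compact interval $J\subset\{\rho>0\}$, independent of $r$, with the following property. Set $\gamma:=e^{-3\alpha r/2}$. There are a core edge $e_0$, a number $a_0$ in the middle half of $J$, and a law $\nu\le e^{Cr^3}\mu^\otimes$ on the other core conductances, such that under $\nu$ and with $a_{e_0}=a_0-i\gamma$,
\[\E|d_{e_0}^TGs|^2\ge e^{\alpha r/2}\beta(s).\]
\end{enumerate}
\end{prop}

\begin{proof}
We prove (i) in the first step and (ii) in the four other steps.

\step1 Proof of (i).\\
Let $\psi^0$ be the value of $Gs$ for some other filling, and let $\tilde\psi$ be obtained by setting $\psi^0$ to zero at inner sites. Then $M\tilde\psi-s$ is supported on the levels $r-1$ and $r$, with norm at most $C\|\psi^0\|_{\ell^2(\Lc)}$. It is therefore a combination of vectors $d_g$ with $g$ in the collar and of vectors $\delta_y$ with $y$ of level $r-1$. By \eqref{site}, we get
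\[Gs=\psi'+\sum_{g\in\text{collar}}c_gGd_g,\qquad\|\psi'\|_{\ell^2(Q)}^2+\sum_g|c_g|^2\le C\|\psi^0\|^2_{\ell^2(\Lc)}.\]
By \eqref{ward}, $|G_{eg}|^2\le\Im G_{gg}$. The latter has bounded mean by \eqref{weg}, and is at most $1$ if $g=e$. The claim follows from the Cauchy--Schwarz inequality.

\step2 A medium with a bound state at energy $\lambda$.\\
By \eqref{hyp}, we can choose $\xi\in(0,\pi)\cap\frac{2\pi}q\Z$ with $q$ odd such that $\bar a:=\lambda/(8\sin^2\frac\xi2)$ satisfies $\rho(\bar a)>0$. Let $J\subset\{\rho>0\}$ be centered at $\bar a$. For $m\in\Z$, define
\[\varphi(m):=e^{-\alpha|m|}\sin(\xi m),\qquad b_m:=\frac\lambda2\,\frac{\sum_{l>m}\varphi(l)}{\varphi(m+1)-\varphi(m)}.\]
The sequence $b$ is $q$-periodic on $m\ge0$, and $b_{-1-m}=b_m$. As $q$ is odd, $\cos(\xi(m+\frac12))$ never vanishes. Summing the geometric series then shows that $b_m\to\bar a$ uniformly as $\alpha\downarrow0$. Fix $\alpha$ so that all the $b_m$ lie in the middle third of $J$.

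The one-dimensional acoustic operator $h$ with conductance $b_m$ on $\{m,m+1\}$ satisfies $h\varphi=\frac\lambda2\varphi$. Restrict it to $|m|<2qr$ with Dirichlet conditions, which $\varphi$ satisfies. Its other eigenvalues stay at distance at least $c$ from $\frac\lambda2$. Indeed, by Floquet theory a second solution satisfies $|\tilde\varphi(m)|\le Ce^{\alpha|m|}$. Given $\psi$ and $f=(h-\frac\lambda2)\psi$, variation of constants gives $\psi(m)=A_m\varphi(m)+B_m\tilde\varphi(m)$, where $B$ vanishes at both ends. Hence
\[|A_m-A_0|\le C\sum_{|l|\le|m|}e^{\alpha|l|}|f(l)|,\qquad|B_m|\le C\sum_{|l|\ge|m|}e^{-\alpha|l|}|f(l)|,\]
so that $\|\psi-A_0\varphi\|\le C\|f\|$.

On the square $|x|_\infty<2qr$, consider $H_0:=t\,h\otimes1+(2-t)\,1\otimes h$. For $t$ in a fixed neighborhood of $1$, its conductances lie in the middle half of $J$. The function $\phi:=\varphi\otimes\varphi$ is an eigenstate with eigenvalue $\lambda$. Each of the $O(r^2)$ other eigenvalues of $H_0-\lambda$ is an affine function of $t$ whose two coefficients are not both small. It thus has modulus less than $r^{-3}$ only on a set of $t$ of measure $O(r^{-3})$. We fix $t$ outside all these sets.

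Let $e_0:=\{(0,1),(1,1)\}$, so that $d_{e_0}^T\phi=\varphi(1)^2\ne0$, and let $a_0$ be its conductance in $H_0$. Set $G_0:=(H_0-\lambda-i\gamma d_{e_0}d_{e_0}^T)^{-1}$. For $\psi=G_0\delta_y$, testing the equation with $\phi$ gives $\gamma|d_{e_0}^T\psi|\le C|\phi(y)|$. Thus $\|(H_0-\lambda)\psi\|\le C$, and $\psi$ is within $Cr^3$ of a multiple of $\phi$. Applying $d_{e_0}^T$ bounds this multiple, and we find
\begin{equation}\label{G0}
|G_0(x,y)|\le Cr^3+\tfrac C\gamma e^{-\alpha(|x|_1+|y|_1)},\qquad G_0d_{e_0}=\tfrac i{\gamma\varphi(1)^2}\phi+O(1).
\end{equation}
The second relation is in fact exact. As $\|G_0\|\le C/\gamma$, both relations persist when each core conductance of $H_0$ is perturbed by at most $\gamma^3$. From now on, $G_0$ includes such a perturbation.

\step3 The base filling.\\
Take a free collar and $a_{e_0}=a_0-i\gamma$. On the other core edges, take the conductances of $H_0$ plus independent uniform noises in $[-\gamma^3,\gamma^3]$. By \eqref{weg} and \eqref{site}, with probability at least $\frac12$,
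\begin{equation}\label{event}
|G(x,y)|\le r^C\qquad\text{for all }x,y\in\Lc.
\end{equation}
We work on this event. Let $\chi$ be the indicator of the levels at most $r-2$. The matrix $W:=M\chi-\chi G_0^{-1}$ is bounded and supported on $\Lc\times\Lc$, and $G\chi=\chi G_0-GWG_0$. Write $|v|_*:=\max_\Lc|G_0v|$. For $v,v'$ supported in $\{\chi=1\}$, this identity and the symmetry of $G$ give
\[\max_\Lc|Gv|\le r^C|v|_*,\qquad|v'^T(G-G_0)v|\le r^C|v|_*|v'|_*.\]
By \eqref{G0}, $|\delta_y|_*\le Cr^3$ if $|y|_1\ge\frac9{10}r$, and $|d_{e_0}|_*\le Ce^{\alpha r/2}$. Hence
\begin{equation}\label{near}
|G(x,y)|\le r^C\qquad\text{for all $x,y\in Q$ of level at least $\tfrac9{10}r$}.
\end{equation}
Now let $y\equiv(1,1)$ modulo $q$ and $\frac9{10}r\le|y|_1\le r-\log^2r$. Then $|\phi(y)|=\sin^2(\xi)e^{-\alpha|y|_1}$, and
\[|(Gd_{e_0})(y)|\ge\big(ce^{\alpha\log^2r}-r^C\big)e^{\alpha r/2}.\]
By \eqref{site}, some edge $g_*\ni y$ therefore satisfies
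\begin{equation}\label{emit}
|G_{g_*e_0}|\ge e^{\alpha r/2}.
\end{equation}

Next, the values of $\psi:=Gs$ on $\Lc$ are controlled by its gradients on the edges of $Q$ that meet $\Lc$ and are not tips. Indeed, use the equation at the sites of level $r-2$, then move outwards along such edges, and finally use the equation at the inner endpoints of the tips. One of these edges, say $g_1$, thus satisfies
\begin{equation}\label{far}
|d_{g_1}^T\psi|^2\ge c\beta(s)/r.
\end{equation}

\step4 Connecting the two waves.\\
Let $P$ be the set of edges of $Q$ within distance $3\log^2r$ of $g_1$. We show that, when the real parts of the conductances in $P$ are resampled with law $\mu$,
\begin{equation}\label{patch}
\E_P|d_{e_0}^TGs|^2\ge\exp(-\log^Cr)\,e^{\alpha r}\beta(s).
\end{equation}
Write $\preceq$ for an inequality up to a factor $\exp(\log^Cr)$. Freeze the conductances outside $P$. For $F=v^TGv'$, both $\Delta:=\det M$ and $\Delta F$ are polynomials of degree at most one in each complex conductance $a_g$, $g\in P$. Set
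\[[F]:=\|\Delta F\|/\|\Delta\|,\]
where $\|\cdot\|$ is the largest modulus of a coefficient. For polynomials of bounded degree in each variable, this norm is equivalent, up to $C^{|P|}$, to the supremum on a fixed polydisc and to the $L^2$ norm for the resampling law. It is also multiplicative up to $C^{|P|}$, by Gelfond's lemma \cite[Lemma~1.6.11]{BG}. We deduce three facts.
\begin{enumerate}[(a)]
\item $[F]^2\preceq\E_P|F|^2$.
\item $|F(a)|\preceq[F]$ at any filling $a$ for which $|G_{gg'}|\le r^C$ for all $g,g'\in P$. Indeed, $\Delta(a')/\Delta(a)=\det\big(\delta_{gg'}+(a'_g-a_g)G_{gg'}\big)$, so that $\|\Delta\|\preceq|\Delta(a)|$.
\item $[v^TGd_g]\,[d_g^TGv']\preceq[v^TGv']$ for $g\in P$. To see this, multiply the identity $\partial_{a_g}(v^TGv')=-(v^TGd_g)(d_g^TGv')$ by $\Delta^2$.
\end{enumerate}

Now let $g\ne g'$ be adjacent edges within distance $2\log^2r$ of $g_1$, where $g$ is not a tip and $g'$ has two inner endpoints. We claim that
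\begin{equation}\label{link}
1\preceq[G_{g'g}].
\end{equation}
Given a small constant $\e$, put the conductance $-i\e^3$ on the edges that meet $g'$, and $-i\e$ on the rest of $P$. Then $|G_{ee'}|\le\e^{-3}$ for $e,e'\in P$, so (b) applies. Consider the seminorm $N(v):=(\sum_k|v_k^TGv|^2)^{1/2}$. By \eqref{ward}, $N(d_e)\le|a_e|^{-1/2}$ for $e\in P$. By \eqref{site}, it follows that $N(\delta_y)\le C$ at nearby inner sites $y$.

If $g$ has two inner endpoints, this gives $N(d_g)\le C$. Otherwise $g=\{x,y\}$ with $x$ of level $r$. As $g$ is not a tip, $x$ has a second inner neighbor $y'$, and the edge $\{x,y'\}$ does not meet $g'$. Hence
\[N(d_g)\le N(d_{\{x,y'\}})+N(\delta_y)+N(\delta_{y'})\le C\e^{-1/2}.\]
In both cases, \eqref{site} at the two endpoints of $g'$ yields
\[|\lambda G_{g'g}+d_{g'}^Td_g|\le C\e^{3/2}N(d_g)\le C\e.\]
Since $|d_{g'}^Td_g|=1$, this proves \eqref{link}.

Choose an edge $g_*$ as in \eqref{emit}, and join $g_1$ to it by a chain of $O(\log^2r)$ adjacent edges within distance $2\log^2r$ of $g_1$, all but the first having inner endpoints. Repeated use of (c) and \eqref{link} gives
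\[[G_{e_0g_*}]\,[d_{g_1}^TGs]\preceq[d_{e_0}^TGs].\]
By \eqref{near}, we may apply (b) at the base filling to both factors on the left. Together with \eqref{emit}, \eqref{far} and (a), this proves \eqref{patch}.

\step5 Conclusion.\\
Define $\nu$ as follows. Start from the base filling, pick an edge uniformly among the $O(r)$ edges of $Q$ that meet $\Lc$, and resample all edges of $Q$ within distance $3\log^2r$ of it. The collar remains free, and $\nu\le(C\gamma^{-3})^{Cr^2}\mu^\otimes$. With probability at least $c/r$, the event \eqref{event} holds and the chosen edge is $g_1$. Thus (ii) follows from \eqref{patch}.
\end{proof}

\section{Proof that the large-scale conductivity vanishes}\label{sec:cond}
For large $n$, set
\[r:=2^n,\quad N:=\exp(r^{10}),\quad p:=N^{-1},\quad\eta:=N^{-2},\quad\ell:=N^3,\quad\e_n:=e^{-\alpha r/4},\]
and let $R$ be the power of two in $[N^{50},2N^{50})$. Primes refer to generation $n+1$, so that $N'=N^{1024}$. The diameters of all networks and the sizes of all test functions below are at most $N^{10^5}$. We denote by $x_k$ the center of the cell of radius $r$ that carries the port $k$. A function $F$ on $\R^2$ is identified with the function $k\mapsto F(x_k)$.

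Let $\nu_{\rm op}$ be the law of the core in Proposition~\ref{prop:cell}(ii). Let $\pi_0$ be obtained from $\Cc_{a_0-i\gamma}$ by spreading its mass outside $J$ uniformly on $J$. Then
\begin{equation}\label{pi0}
|\pi_0-\Cc_{a_0-i\gamma}|\le C\gamma\,\Cc_{-i}.
\end{equation}
To \emph{close} the port on $e_0$ means to replace $a_0-i\gamma$ by an independent sample of $\pi_0$. This turns $\nu_{\rm op}$ into a law $\nu_{\rm cl}\le e^{Cr^3}\mu^\otimes\le p^{-1/2}\mu^\otimes$.

To close a port of strength $\eta$ on an edge of real conductance $b$, we use the Metropolis rule. Remove the port, draw $a$ from $\Cc_{b-i\eta}$, and replace $b$ by $a$ with probability $1\wedge\frac{\rho(a)}{\rho(b)}$. The resulting kernel $\pi_b$ preserves $\mu$. Rejected pairs $(b,a)$ have density
\[\frac\eta{\pi((a-b)^2+\eta^2)}\,(\rho(b)-\rho(a))_+.\]
As $\rho$ is Lipschitz with compact support, integrating over either variable gives
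\begin{equation}\label{pib}
\int|\pi_b-\Cc_{b-i\eta}|\,\mu(db)\le C\eta\log\tfrac1\eta\;\Cc_{-i}.
\end{equation}

A cell is \emph{physical} if its conductances are i.i.d.\ with law $\mu$. It is \emph{active} if it has a free collar with a port of strength $\eta$ on each edge, and a core with law
\[\mu^\otimes+p(\nu_{\rm op}-\nu_{\rm cl}).\]
Distinct cells are always independent. Closing all the ports of an active cell makes it physical. In the network formed by active cells within distance $3\ell$ of a cell $Q$, define the \emph{conductivity}
\[D_n:=|Q|^{-1}\,\E\sum_{k\in Q}\Gamma_k(x)<\infty.\]

\begin{prop}\label{prop:D}
We have $D_n\to0$ as $n\uparrow\infty$.
\end{prop}

The proof takes five steps. The first two are used again in Section~\ref{sec:loc}. In these two steps, collars may carry additional deterministic ports of strength at most $\eta$, which are never closed.

\step1 Locality.\\
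Let $U_1\subset U_2$ be unions of cells, such that $U_1$ is at distance at least $\ell/2$ from the complement of $U_2$ and all cells of $U_2\setminus U_1$ are active. We claim that for ports $j,k\in U_1$,
\begin{equation}\label{loc}
\sum_{l\notin U_2}|S_{lk}|^2=O(N^{-\infty}),\qquad|S_{jk}-\tilde S_{jk}|=O(N^{-\infty}),
\end{equation}
where $\tilde S$ is obtained by any change of the network outside $U_2$.

Set $V_0:=U_1$, and obtain $V_{m+1}$ by adding to $V_m$ the cells that touch it. Let $F_m\le1$ be the power absorbed from $\psi=Gv_k$ outside $V_m$. By Green's identity, $F_m$ is the flux of $\psi$ through the boundary of $V_m$. It is therefore bounded by $C\sum|\psi|^2$, the sum running over the sets $\Lc$ of the cells of $V_{m+1}\setminus V_m$. By \eqref{site}, this sum is controlled by the gradients of $\psi$ on the collars of these cells, hence by $C\eta^{-1}(F_m-F_{m+1})$. Thus $F_{m+1}\le(1-c\eta)F_m$ as long as $V_{m+1}\subset U_2$. As $\eta\ell/r=N/r$, the first claim follows. For the second, Green's identity writes $S_{jk}-\tilde S_{jk}$ as a bilinear boundary term in $Gv_k$ and $\tilde Gv_j$ on a set $V_m$ halfway between $U_1$ and the complement of $U_2$. Both functions are $O(N^{-\infty})$ there.

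Assume that all cells within distance $3\ell$ of $Q$ are active. By \eqref{loc}, up to $O(N^{-\infty})$, the quantity $\sum_{k\in Q}\Gamma_k(x)$ depends only on these cells, only involves ports within distance $\ell$ of $Q$, is bounded by $Cr\ell^2$, and has mean $|Q|D_n$. Likewise, let $F$ be a Lipschitz function such that all cells within distance $4\ell$ of the support of $\nabla F$ are active. Two ports at distance more than $\ell$ at which $F$ differs are separated by an active layer. Therefore, whatever the rest of the network,
\begin{equation}\label{dir}
\E\,\Ec(F)\le D_n\sum_Q|Q|\sup_{\dist(\cdot,Q)\le2\ell}|\nabla F|^2+O(N^{-\infty}).
\end{equation}

\step2 Closing ports almost decreases the energy.\\
Let $U$ be a family of active cells, independent of the rest of the network. Let $f$ be a deterministic function of the location of the ports that is constant on each cell of $U$. Denote by $\Ec^+$ the energy after the ports of $U$ are closed, and by $\mathcal F$ the $\sigma$-algebra of the initial network. We claim that
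\begin{equation}\label{comp}
\E\Big[\big(\E[\Ec^+(f)|\mathcal F]-\Ec(f)\big)_+\Big]\le\e_n\,\E\,\Ec(f)+O(N^{-\infty}).
\end{equation}

Close each port at an independent exponential time of mean one, and let $\Ec_t$ be the energy at time $t$. Consider an open port with complex conductance $\zeta$ and closing law $\pi$. By Lemma~\ref{lem:port},
\[\int\Ec^a\,\pi(da)-\Ec^\zeta\le\int|\Ec^a-\Ec^{-i}|\,|\pi-\Cc_\zeta|(da).\]
Let $Z_t$ be the sum of the right-hand sides over the ports of $U$ that remain to be closed at time $t$. Then $\Ec_t-\int_0^tZ$ is a supermartingale.

At a fixed time $t$, the cells are still independent. Given which ports are open, each collar is still free. A core has an open port with probability $pe^{-t}$, and then it has law $\nu_{\rm op}$. Condition on the exterior of a cell $Q$ of $U$, and set
\[\beta_Q:=\sum_{j\notin Q}|f_j-f_Q|^2\beta(v_j).\]
Proposition~\ref{prop:cell}(i) gives $\E\,\Gamma^e\le Cr\beta_Q$ for each edge $e$ of $Q$. We now use \eqref{pi0}, \eqref{pib}, and Lemma~\ref{lem:port} with $\tau=\exp(r^{12})$. For \eqref{pib}, note that $\Ec^a-\Ec^{-i}$ does not depend on the current real conductance $b$. The contribution of $Q$ to $\E Z_t$ is then at most
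\[r^Ce^{-t}(p\gamma+\eta)\beta_Q+O(N^{-\infty}).\]
On the other hand, by Proposition~\ref{prop:cell}(ii), the port on $e_0$ contributes at least $pe^{-t}\gamma e^{\alpha r/2}\beta_Q$ to $\E\,\Ec_t$. Since $\eta\le p\gamma$, summing over the cells yields
\[\E Z_t\le r^Ce^{-\alpha r/2}\,\E\,\Ec_t+O(N^{-\infty}).\]
By Gronwall's lemma, $\int_0^{r^{12}}\E Z_t\,dt\le\e_n\E\,\Ec_0+O(N^{-\infty})$. At time $r^{12}$, all ports are closed except with probability $O(N^{-\infty})$. As energies are polynomially bounded in $N$, this proves \eqref{comp}.

\step3 Convergence of the conductivities.\\
Let $\Omega$ be a cell of radius $R$, centered at the origin and viewed as a network by itself. Its \emph{frame} consists of the cells of radius $r$ within distance $\sqrt R$ of its boundary. Let $|\Omega|E_n$ be the mean of $\Ec(x)$ when the frame is active and all other cells are physical. We claim that
\begin{equation}\label{mono}
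E_n\le(1+\e_n)D_n+\e_n,\qquad D_{n+1}\le(1+C\e_n)E_n+C\e_n.
\end{equation}
Since $\sum\e_n<\infty$, this implies that $D_n$ and $E_n$ converge to the same finite limit $D\ge0$.

When all cells of $\Omega$ are active, Step~1 gives
\begin{equation}\label{full}
\E\,\Ec(x)=|\Omega|D_n+O(R\ell^3).
\end{equation}
The first inequality in \eqref{mono} follows by \eqref{comp}.

For the second, we first check that adding ports of strength $\eta'$ on the collars of generation $n+1$ changes $|\Omega|E_n$ by at most $1$. If $\tilde G$ is the new inverse, the resolvent identity and \eqref{ward} bound the change of each entry of $S$ by
\[2\eta'\sum_g(\Im G_{gg})^{\frac12}(\Im\tilde G_{gg})^{\frac12},\]
the sum running over the edges of these collars. By \eqref{weg}, this has mean at most $C\eta'R^2$, and each new port satisfies $\E\,m_k\le C\eta'$. The mean energy thus changes by at most $C\eta'R^8\le1$.

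Now consider a cell $\Omega'$ of radius $R'$ that is filled with active cells of generation $n+1$. We sample each of their cores as follows. With probability $\sqrt{p'}$, the core is \emph{exceptional} and has law $\mu^\otimes+\sqrt{p'}(\nu'_{\rm op}-\nu'_{\rm cl})$. Otherwise it has law $\mu^\otimes$. Tile $\Omega'$ with copies of $\Omega$, and call a tile \emph{bad} if it contains an exceptional core. Tiles are bad independently, with probability at most $N^{-400}$.

In each good tile, make the frame active at generation $n$, while keeping the ports of strength $\eta'$. Closing the new ports restores the law of the original network. Before they are closed, Step~1 bounds the mean contributions to $\Ec(x)$ per tile as follows.
\begin{enumerate}[---]
\item The ports of a good tile at distance at least $4\ell$ from its boundary contribute at most $|\Omega|E_n+2$.
\item Within distance $4\ell$ of a cluster of $m$ touching bad tiles, there are at most $CmR^2$ ports, each with $\Gamma_k(x)\le Cm^2R^2$. A given tile lies in such a cluster with probability at most $(CN^{-400})^m$. The mean contribution is at most $CR^4N^{-400}\le1$.
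\item The remaining ports contribute at most $CR\ell^3$.
\end{enumerate}
By \eqref{comp}, the original network therefore satisfies $\E\,\Ec(x)\le(1+\e_n)(E_n+\e_n)|\Omega'|$. Replacing the positions $x_k$ by the centers of the cells of radius $2r$ changes $\Ec(x)^{1/2}$ by at most $Cr(\sum_km_k)^{1/2}$, and $\E\sum_km_k\le C(\eta'+p')|\Omega'|$. The second inequality in \eqref{mono} now follows from \eqref{full} at generation $n+1$.

\step4 Linear functions are almost harmonic.\\
Fix a small $\theta>0$. Let $K$ be the union of the cells of $\Omega$ with centers in $\{|x|\le\theta^2R\}$, and let $\mathcal B$ be the frame. In the \emph{mixed network}, $K$ and $\mathcal B$ are active and all other cells are physical. Let $v:=x1_K$. We claim that in this network, as $n\uparrow\infty$,
\begin{equation}\label{harm}
\E\,\Ec(x)\le(D+o(1))|\Omega|,\qquad\E|\Ec(x,v)|=o(R^2).
\end{equation}
The first bound follows from \eqref{full} and \eqref{comp}. Next, $|v_j-v_k|\le|x_j-x_k|$ for all ports, so that $\Ec(v)\le\Ec(x)$. Once the ports of $K$ are closed, the functions $x\pm tv$ both coincide with $x$. Apply \eqref{comp} to these two functions, and choose the better sign given $\mathcal F$. For fixed $0<t<1$, we get
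\[|\Omega|E_n\le(1+t^2)\,\E\,\Ec(x)-2t\,\E|\Ec(x,v)|+o(R^2).\]
As $E_n\to D$, the second bound follows by letting $n\uparrow\infty$ and then $t\downarrow0$.

\step5 Proof that $D=0$.\\
Assume that $D>0$. The \emph{ring} is the union of the cells with centers in $\{\theta R\le|x|\le2\theta R\}$. In the mixed network, add a port of strength $\kappa/R$ on every edge of the ring. Write the scattering matrix as in \eqref{close}, the ring ports forming the second group. Then $S_z$ is the scattering matrix of the mixed network with all ring conductances shifted by $w\kappa/R$. We denote its energy by $\Ec_z$. The parameters are chosen in the order $\theta,\kappa,\e,n$, and we use four estimates.

\smallskip
(a) {\it With probability at least $\frac9{10}$, we have $\|T\|_2^2\le\vartheta:=C(D+1)/\log\frac1\theta$.}

Let $F$ be the radial function equal to $1$ for $\frac12\theta R\le|x|\le4\theta R$, equal to $0$ for $|x|\le2\theta^2R$ and for $|x|\ge\frac12R$, and affine in $\log|x|$ in between. Then $2\|T\|_2^2=\Ec(F)$. If all cells outside the ring are active, \eqref{dir} bounds $\E\,\Ec(F)$ by $CD/\log\frac1\theta+o(1)$. We conclude by \eqref{comp} and Markov's inequality. This is the only place where the capacity of planar annuli is used.

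\smallskip
(b) {\it With probability tending to one, $\sum_{j,k\in K}|A_{jk}|^2|x_j-x_k|^2\ge D\theta^4R^2$.}

Keep only the cells at distance at least $4\ell$ from the boundary of $K$. By Step~1, their contributions are, up to $O(N^{-\infty})$, bounded by $Cr\ell^2$, independent at distance $C\ell$, and of mean $|Q|D_n$. Their total area is $(\pi+o(1))\theta^4R^2$, so Chebyshev's inequality applies.

\smallskip
(c) {\it If $\|T\|_2\le1$ and $\kappa\theta$ is large, the block of $A$ between $K$ and $\mathcal B$ satisfies $\|A_{\mathcal BK}\|_2\le Ce^{-c\kappa\theta}$.}

For $k\in K$, let $F(t)$ be the power absorbed from $Gv_k$ outside the disc of radius $t$. For radii inside the ring, the flux argument of Step~1 gives $F(t)\le CR\kappa^{-1}(F(t-4)-F(t+4))$. Hence $F$ decreases by a factor $e^{-c\kappa\theta}$ across the ring. Summing over $k$, we get $\|A_{\mathcal BK}\|_2^2\le e^{-c\kappa\theta}(\|T\|_2^2+\|A_{\mathcal BK}\|_2^2)$.

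\smallskip
(d) {\it Given $\e>0$, for large $n$ and with probability at least $\frac34$, the set $Z$ of points of the circle where $|\Ec_z(x,v)|\le\e R^2$ and $\Ec_z(x)\le C(D+1)R^2$ has measure at least $c_\kappa>0$, independently of $\e$.}

By \eqref{hyp}, the squared Hellinger distance between $\mu$ and its translate by $h$ is at most $Ch^2$. The ring has at most $CR^2$ edges. For $|w|\le c/\kappa$, the shift thus changes the law of the mixed network by at most $\frac1{20}$ in total variation. By \eqref{harm}, each such $w$ gives a point of $Z$ with probability at least $\frac9{10}-o(1)$. We conclude by Fubini's theorem and Markov's inequality.

\smallskip
Take $\theta$ so small that $\vartheta\le\frac12$, and fix a realization for which (a)--(d) all hold. Consider the rational function
\[\Xi(z):=2\tr(xv)-2\tr(vS_z^{-1}xS_z),\]
which equals $\Ec_z(x,v)$ on the circle. As $AA^*=1-TT^*$, we have
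\[|\det A|^2\ge1-\|T\|_2^2\ge\tfrac12,\qquad\|A^{-1}-A^*\|_1\le2\vartheta.\]
Writing $x=v+x1_{\mathcal B}$, we obtain
\[\Xi(0)=2\tr(v^2)-2\tr(vA^*vA)+O\big(\vartheta\theta^4R^2+R^2\|A_{\mathcal BK}\|_2\big).\]
The first two terms form the energy of $v$, extended by zero to the ring ports. By (b), this energy is at least $D\theta^4R^2$. Choosing $\theta$ small and then $\kappa$ large, we deduce from (c) that
\begin{equation}\label{center}
|\Xi(0)|\ge\tfrac12D\theta^4R^2.
\end{equation}

On the circle, $S_z$ is unitary and has mean $A$. Hence $\fint\|S_z-A\|_2^2=\|T\|_2^2\le1$. Moreover, $\|[x,S_z-A]\|_2\le CR\|S_z-A\|_2$. Evaluating at a suitable point of $Z$ gives $\|[x,A]\|_2\le C_\kappa R$, and therefore
\[\fint|\Xi|\le\fint\Ec_z(x)\le C_\kappa R^2,\]
where $C_\kappa$ may depend on $D$ but not on $\e$ or $n$.

By Cramer's rule, $\det(S_z)\Xi(z)$ is bounded and holomorphic in the disc. On the circle, its modulus is $|\Xi|$. The submean inequality for its logarithm gives
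\[\log\frac{|\det A|\,|\Xi(0)|}{R^2}\le\fint\log\frac{|\Xi|}{R^2}\le c_\kappa\log\e+C_\kappa.\]
For $\e$ small enough, this contradicts \eqref{center}. Hence $D=0$, and Proposition~\ref{prop:D} is proved.\qed

\section{Proof of localization}\label{sec:loc}

\subsection{Proof of Theorem~\ref{th:ins}}
Let $L=L_n:=6\lceil N^{100}\rceil$ and $o\in\Lambda_{L/3}$. Put a port of strength one on each site of $\partial\Lambda_L$. At $o$, put a complex potential $\zeta$ with $\Im\zeta<0$, viewed as a real potential and a port. Set $r_j:=4^jN^{50}$, and let $j_*\ge c\log N$ be the largest index with $r_{j_*}\le L/4$.

In the $j$-th network, the cells whose centers lie at a distance in $[r_j,r_{j_*})$ from $o$ are active, and all other edges are physical. We pass from $j$ to $j+1$ by closing the ports of one annulus. Let $m_j(\zeta):=1-|S_{oo}|^2$ in the $j$-th network. Then $m_{j_*}(-i)$ has the law of $\mathcal T_L(o)$.

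\step1 Estimate for a fixed impedance.\\
We show that there is $\vartheta_n\to0$ such that, uniformly in $\zeta$, $o$ and $j<j_*$,
\begin{equation}\label{fixed}
\E\,m_{j+1}(\zeta)\le2\,\E\min(m_j(\zeta),\vartheta_n)+\e_n\E\,m_j(\zeta)+O(N^{-\infty}).
\end{equation}
Let $\mathcal G$ be generated by the cells within distance $\frac32r_j$ of $o$, both before and after closing. By \eqref{loc}, $m_j=\tilde m+O(N^{-\infty})$, where $\tilde m\in[0,1]$ depends only on the state of these cells before closing.

Close their ports first, and condition on $\mathcal G$. Let $F$ be the radial function around $o$ that decreases affinely from $1$ to $0$ between the radii $2r_j$ and $3r_j$. After the rest of the annulus is closed, its energy is $2m_{j+1}$. By \eqref{dir}, \eqref{comp} and Proposition~\ref{prop:D},
\[\E[m_{j+1}|\mathcal G]\le\vartheta_n:=CD_n+N^{-1}\to0.\]
We use this bound on the event $\{\tilde m>\vartheta_n\}$. On the complementary event, we apply \eqref{comp} to the indicator of the port at $o$, whose energy is $2m_j$ before closing and $2m_{j+1}$ afterwards. This gives
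\[\E\,m_{j+1}\le\vartheta_n\Pm[\tilde m>\vartheta_n]+\E[m_j1_{\tilde m\le\vartheta_n}]+\e_n\E\,m_j+O(N^{-\infty}),\]
and \eqref{fixed} follows.

\step2 Averaging over the impedance.\\
By the Schur complement formula, $G(o,o)=(h_j+\zeta)^{-1}$, where $\Im h_j\le0$ and $h_j$ does not depend on $\zeta$. Thus $S_{oo}=(h_j+\bar\zeta)/(h_j+\zeta)$. Let $z_j$ and $\omega$ be the images of $h_j$ and $-\bar\zeta$ under the map $h\mapsto\frac{h+i}{h-i}$. Then $\omega$ ranges over the unit disc, and
\[m_j(\zeta)=\frac{(1-|z_j|^2)(1-|\omega|^2)}{|1-\bar\omega z_j|^2},\qquad m_j(-i)=1-|z_j|^2.\]
Let $\Upsilon$ be the measure on the disc with density $(1-|\omega|^2)^{-3/2}$. For $t>-1$ and $b>0$, the Forelli--Rudin estimate \cite[Proposition~1.4.10]{Rudin} states that
\[\int_{|\omega|<1}\frac{(1-|\omega|^2)^t}{|1-\bar\omega z|^{2+t+b}}\,d^2\omega\asymp(1-|z|^2)^{-b}.\]
With $t=u-\frac32$ and $b=u-\frac12$, it yields
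\[\int m_j^u\,d\Upsilon\asymp m_j(-i)^{\frac12}\qquad\text{for }u\in\{\tfrac34,1\}.\]
The region $\{1-|\omega|^2<\delta\}$ contributes at most $C\delta^{1/2}$ to $\int m_{j+1}\,d\Upsilon$, since the Poisson kernel has mean one on circles. Its complement has measure at most $C\delta^{-1/2}$. Integrate \eqref{fixed} over this complement, use $\min(m,\vartheta)\le\vartheta^{1/4}m^{3/4}$, and take for $\delta$ an arbitrary negative power of $N$. We obtain
\[\E\big[m_{j+1}(-i)^{\frac12}\big]\le C\big(\vartheta_n^{1/4}+\e_n\big)\,\E\big[m_j(-i)^{\frac12}\big]+O(N^{-\infty}).\]
The prefactor tends to $0$, and we can iterate $j_*\ge c\log N$ times. Hence $\E[\mathcal T_L(o)^{1/2}]=O(N^{-\infty})$.\qed

\subsection{Proof of Theorem~\ref{th:main}}
We appeal to the bootstrap multiscale analysis of Germinet and Klein \cite{GK}, in its lattice form (see \cite[Sections~4--6]{Klein}). Consider a bounded ergodic nearest-neighbor operator on $\Z^d$ whose restrictions to boxes are independent beyond a fixed distance. Assume the Wegner estimate
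\[\Pm[\dist(E,\sigma(H_L))\le\e]\le C\e L^d\]
for $E$ near $\lambda$. Assume also that, for some $\theta>d$,
\begin{equation}\label{init}
\limsup_{L\uparrow\infty,\ 6|L}\ \Pm\Big[\big\|1_{\partial\Lambda_L}(H_L-\lambda)^{-1}1_{\Lambda_{L/3}}\big\|\le L^{-\theta}\Big]>1-841^{-d}.
\end{equation}
Then, in an open interval containing $\lambda$, the spectrum is almost surely pure point with exponentially decaying eigenstates, and \eqref{dyn} holds on compact subintervals.

The Wegner estimate holds near every $\lambda>0$. Indeed, for an interval $I\subset[\frac\lambda2,\infty)$,
\[\tr1_I(H_L)\le\tfrac2\lambda\sum_ea_e\,d_e^T1_I(H_L)d_e,\]
and each term has mean at most $C|I|$ by rank-one spectral averaging in $a_e$.

To check \eqref{init}, write $\Pi:=1_{\partial\Lambda_L}$ and
\[G:=(H_L-\lambda)^{-1},\qquad G^\partial:=(H_L-\lambda-i\Pi)^{-1},\qquad G^o:=(H_L-\lambda-i\Pi-i1_{\{o\}})^{-1}.\]
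By \eqref{ward}, $\|\Pi G^\partial\Pi\|\le1$. Two applications of the resolvent identity then give $\|G^\partial\|\le\|G\|+2\|G\|^2$. Furthermore,
\[G^\partial(o,y)=(1-iG^\partial(o,o))\,G^o(o,y),\qquad G=G^\partial-iG^\partial\Pi G.\]
Therefore
\[\|\Pi G\delta_o\|\le C(1+\|G\|)^3\,\mathcal T_L(o)^{\frac12}.\]
By the Wegner estimate, $\|G\|\le L^3$ with probability at least $1-C/L$. By Theorem~\ref{th:ins} and a union bound over $o$, the probability in \eqref{init} thus tends to one along $L=L_n$, for every $\theta$.

Localization consequently holds near every $\lambda\in(0,8)$. Item (ii) follows by compactness. For item (i), it remains to note that $0$ and $8$ are not eigenvalues. Indeed, by \eqref{ell}, an eigenstate at either energy would have constant modulus.\qed

\end{document}
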